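\documentclass[11pt]{article}
\usepackage{palatino,amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\QMA}{\mathrm{QMA}}
\newcommand{\QSi}{\mathrm{Q}\Sigma}
\newcommand{\NEXP}{\mathrm{NEXP}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\hsep}{h_{\mathrm{Sep}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
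\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf The third level of the quantum polynomial hierarchy\\ at subpolynomial gaps, with applications to $\QMA(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gharibian, Santha, Sikora, Sundaram and Yirka proved $\QMA(2)\subseteq\QSi_3\subseteq\NEXP$, with equality when the promise gap may be inverse polynomial in the dimension $d$ of the proofs. We show that the underlying optimization problem becomes much easier at every larger gap. The value of a $\QSi_3$ protocol can be approximated to additive error $d^{-\alpha}$ in deterministic time $\exp(d^{O(1/\log(1/\alpha))})$. In particular, $\QSi_3$ and $\QMA(2)$ with $p$-qubit proofs can be simulated in time $2^{2^{O(p/\log p)}}$. The best previous bound for $\QMA(2)$ was $\exp(\widetilde O(\sqrt d))$, for constant gap. This locates the $\NP$-hardness threshold of the best separable state problem: unless $\NP$ has algorithms running in time $2^{n^{o(1)}}$, the problem is $\NP$-hard for error $d^{-\alpha}$ with any constant $\alpha>0$, and is not $\NP$-hard for error $d^{-o(1)}$. These results follow from an algorithm for maximizing bounded Hermitian polynomials of degree $d^{o(1)}$ over pure states. Its analysis uses recovery maps to turn entropy into directions along which an optimal proof can be moved at almost no cost.
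\end{abstract}

\section{Introduction}\label{sec:intro}

In the quantum polynomial hierarchy of Gharibian, Santha, Sikora, Sundaram and Yirka~\cite{GSSSY18}, two competing provers take turns sending unentangled mixed states to a quantum verifier. The second level lies in PSPACE. The third level, $\QSi_3$, asks for the value
\begin{equation}\label{eq:val}
\mathrm{val}(C)=\max_{\rho_1}\min_{\rho_2}\max_{\rho_3}\ \tr\,C(\rho_1\otimes\rho_2\otimes\rho_3),
\end{equation}
where $0\preceq C\preceq I$ is the accepting operator and each $\rho_i$ is a state of dimension $d=2^p$. If $C$ ignores $\rho_2$, this is the \emph{best separable state} value $\hsep$, which governs $\QMA(2)$.

The best known upper bound on both classes is $\NEXP$, and it is obtained by guessing all entries of $\rho_1$. Some such guess appears to be necessary when the promise gap is $1/\poly(d)$, since then both classes equal $\NEXP$~\cite{Per12,GSSSY18}, and approximating $\hsep$ is $\NP$-hard~\cite{BT09,LNN12}. For larger gaps the picture has been far less clear. Even at constant gap the fastest algorithms for $\hsep$ take time $\exp(\widetilde O(\sqrt d))$~\cite{BKS17,JWX26a}, which leaves room for $\NP$-hardness. Here we show that a polynomially small gap is essential for such hardness, both for $\QMA(2)$ and for $\QSi_3$.

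\subsection{Results, techniques, and discussion}

We state the results under three headings. Throughout, $\alpha$ is any number with $(\log d)^{-1/3}\le\alpha\le 1/2$.

\paragraph{1. Maximizing bounded polynomials over pure states.}
Everything else follows from one algorithm.

\begin{theorem}\label{thm:main}
Let $0<\eps\le1$ and $k/\eps\le d^{\alpha}$. Given a Hermitian operator $f$ on $(\C^d)^{\otimes k}$ with $\norm f\le1$, one can find a unit vector $\phi$ that maximizes $\bra{\phi^{\otimes k}}f\ket{\phi^{\otimes k}}$ up to additive error $\eps$, in deterministic time $\exp(d^{O(1/\log(1/\alpha))})$.
\end{theorem}

The running time is $\exp(d^{o(1)})$ whenever $k/\eps=d^{o(1)}$. It is $\exp(d^{O(1/\log\log d)})$ whenever $k/\eps\le\exp((\log d)^{2/3})$.

The algorithm tries to \emph{learn} an optimal vector $\psi$ by multiplicative weights, guessing at each step which of a short list of tests distinguishes $\psi$ from its current model. On its own this fails when optimal vectors come in large continuous families. For example, they could be all vectors $a\otimes b\otimes c$ in a tensor product structure that is hidden in $f$. Then no guess singles one out. However, $\psi$ can be moved at no cost towards the top of a \emph{random} observable that acts on the factor $a$ alone, and this is progress too. So we have to find such observables, for an arbitrary $f$.

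In the example, we can find them by differentiating. The derivatives of $a\otimes b\otimes c$ in the cost-free directions of the factor $c$ span $a\otimes b\otimes\C^m$. Differentiating again gives $a\otimes\C^m\otimes\C^m$. Pairing the projector onto this last space with a random matrix gives a random observable on $a$.

For general $f$, we prove that the subspace keeps growing. Theorem~\ref{thm:soft} says, roughly, that a subspace depending polynomially on $\psi$ either can be learned from a short guess, or moves along a large number $R$ of cost-free directions. Its proof is entropic. If the subspace cannot be learned, then a recovery map that adds copies to a model of $\psi$ must create entropy, while hardly moving $\psi$. Since $\psi$ is optimal, only many cost-free directions can hold this entropy. Each differentiation therefore multiplies the dimension by about $R$, and after $\log d/\log R$ rounds we must have found the observables we need.

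\paragraph{2. $\QSi_3$ and $\QMA(2)$.}
Because Theorem~\ref{thm:main} allows growing degree, it can absorb the universal quantifier in~\eqref{eq:val}.

\begin{theorem}\label{thm:qs3}
The value $\mathrm{val}(C)$ can be approximated to additive error $d^{-\alpha}$ in deterministic time $\exp(d^{O(1/\log(1/\alpha))})$. Hence a $\QSi_3$ or $\QMA(2)$ protocol with $p$-qubit proofs and gap at least $2^{-p^{2/3}}$ can be simulated in deterministic time $2^{\poly(n)}\cdot2^{2^{O(p/\log p)}}$.
\end{theorem}

The same bound holds for $\hsep$ with up to $d^{\alpha}$ unentangled provers (Remark~\ref{rem:many}). Constant-gap protocols for 3SAT are known that use $\widetilde O(\sqrt n)$ proofs of $O(\log n)$ qubits each~\cite{ABDFS09}. Our result is evidence that $n^{o(1)}$ such proofs do not suffice.

\paragraph{3. The hardness threshold.}

\begin{corollary}\label{cor:threshold}
\begin{enumerate}
\item Unless $\NP\subseteq\mathrm{DTIME}(2^{n^{o(1)}})$, approximating $\hsep$ or $\mathrm{val}$ to additive error $d^{-o(1)}$ is not $\NP$-hard. For error $d^{-a}$, with any constant $a>0$, both problems are $\NP$-hard.
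\item Every problem that has a $\QSi_3$ or $\QMA(2)$ protocol with $O(\log n)$-qubit proofs and gap $n^{-o(1)}$ can be solved in quantum time $2^{n^{o(1)}}$.
\end{enumerate}
\end{corollary}

We stress what is \emph{not} proved. We do not show $\QMA(2)\subseteq\mathrm{EXP}$. Since $p$ may be any polynomial, Theorem~\ref{thm:qs3} does not rule out $\QMA(2)=\NEXP$.

\subsection{Related work}

The closest earlier algorithm is due to Barak, Kothari and Steurer~\cite{BKS17}, who obtained time $\exp(\widetilde O(\sqrt d/\eps^2))$ for $\hsep$ with perfect completeness. Their analysis was simplified and sharpened in~\cite{JWX26b,AHR26}. Jeronimo, Wu and Xu~\cite{JWX26a} removed the completeness assumption, with time $\exp(\widetilde O(\sqrt d/\eps))$. Faster algorithms are known for one-way LOCC measurements~\cite{BCY11} and for operators of bounded Frobenius norm~\cite{SW12,Mal26}. In the other direction, the Exponential Time Hypothesis rules out polynomial time at constant gap~\cite{HM13}.

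Bostanci et al.~\cite{BGH26} showed that disentanglers need inputs of $d^{\Omega(1)}$ qubits, so the symmetric extension hierarchy cannot give Theorem~\ref{thm:main}. Our algorithm is a search and not a convex relaxation. For later work on the hierarchy itself, see~\cite{AGKR24,GR25}. We know of no earlier algorithm for $\QSi_3$ that improves substantially on searching for the first proof.

Several of our tools are borrowed. Learning a state against a class of tests comes from matrix multiplicative weights and the online learning of quantum states~\cite{AK07,ACHKN18}. We use it as in the regularity lemma of~\cite{TTV09}. Removing correlations by measuring a few copies follows~\cite{RT12,BH13}. Combining the chain rule for conditional mutual information with a recovery map follows~\cite{BCY11,LW18,FR15}. The alternative between making progress and rounding is in the spirit of~\cite{BKS17}. The growing subspaces are robust versions of the osculating spaces of projective geometry~\cite{GH79}. Our treatment of the universal quantifier is a variant of the quantum OR lemma~\cite{HLM17}.

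\subsection{Open questions}

Each differentiation in Section~\ref{sec:alg} raises the degree to a constant power. This limits us to $O(\log\log d)$ rounds, and it is the source of the exponent in Theorem~\ref{thm:main}. Can the degree be kept polylogarithmic throughout? The rest of the argument would then be a plausible route to $\QSi_3\subseteq\mathrm{EXP}$. It is also open whether Theorem~\ref{thm:qs3} extends to higher levels of the hierarchy, where the inner optimization is no longer convex.

\paragraph{Organization:} Section~\ref{sec:prelim} sets up notation and learning lemmas. Section~\ref{sec:soft} proves the entropic theorem, Section~\ref{sec:alg} proves Theorem~\ref{thm:main}, and Section~\ref{sec:apps} gives the applications.

\section{Definitions, preliminaries, and basic properties}\label{sec:prelim}

A promise problem is in $\QSi_3(c,s)$ if there is a uniform polynomial-size quantum verifier whose accepting operator $C$ has $\mathrm{val}(C)\ge c$ on yes-instances and $\mathrm{val}(C)\le s$ on no-instances. The \emph{gap} is $c-s$.

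Logarithms are natural. We write $\norm\cdot$ for the operator norm, $\norm\cdot_2$ for the Frobenius norm, $S$ for entropy and $\mathrm D$ for relative entropy. The symmetric subspace of $(\C^d)^{\otimes k}$ is $\Sym^k$, and $\phi^k$ abbreviates $\phi^{\otimes k}$ or its projector. All implied constants are absolute, including those in $\poly(\cdot)$.

\subsection{Forms}

\begin{definition}
A \emph{form of degree $k$ on $V$} is an operator $U$ on $\Sym^k\otimes V$. Its value at a unit vector $\phi$ is the operator $U[\phi]=(\bra{\phi^k}\otimes I)U(\ket{\phi^k}\otimes I)$ on $V$. The form is \emph{scalar} if $V=\C$. More generally, for $U$ on $\cK\otimes V$ and a state $\Psi$ on $\cK$, put $U[\Psi]=\tr_{\cK}((\Psi\otimes I)U)$.
\end{definition}

Any operator on $(\C^d)^{\otimes k}\otimes V$ gives a form by compression to $\Sym^k\otimes V$. This preserves its values and does not increase its norm. In particular, a form of degree $k$ can be \emph{padded} to any degree $K\ge k$; the result is the average of $U$ over all $k$-subsets of the $K$ copies. The pointwise product of two forms is a form, whose degree is the sum of the degrees and whose norm is at most the product of the norms. The swap operator gives the form $\phi\mapsto\ket\phi\bra\phi$. A form with Hermitian values may be replaced by its Hermitian part.

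For $v\perp\phi$ let $\iota v=\sum_i\phi^{i-1}\otimes v\otimes\phi^{k-i}$, so that $\norm{\iota v}=\sqrt k\norm v$. Define
\[
\partial_vU=\bra{\phi^k}U\ket{\iota v},\qquad \nabla U:\phi^\perp\otimes V\to V,\quad v\otimes x\mapsto(\partial_vU)x .
\]
Then $\norm{\nabla U}\le\sqrt k\norm U$. For a Hermitian scalar form, define the operator $\Hess U[\phi]=\iota^\dagger U\iota-kU[\phi]I$ on $\phi^\perp$. Its norm is at most $2k\norm U$.

Let $v\perp\phi$ be a unit vector and $\phi_z=(\phi+zv)/\sqrt{1+|z|^2}$, where $\sqrt k|z|\le1$. Expanding $\phi_z^k$ gives
\begin{equation}\label{eq:taylor}
U[\phi_z]=U[\phi]+2\Re(z\,\partial_vU)+|z|^2\bra v\Hess U\ket v+\Re(z^2u)+O\big(\norm U(\sqrt k|z|)^3\big)
\end{equation}
for some $u\in\C$ with $|u|\le2k\norm U$. So $\partial_vU$ and $\Hess U$ depend only on the values of $U$.

We extend $\Hess U[\phi]$ by zero on $\phi$. With $Q=I-\ket\phi\bra\phi$ it equals $Q\big(k^2\bra{\phi^{k-1}}U\ket{\phi^{k-1}}-kU[\phi]\big)Q$. Thus it is itself a form on $\C^d$, of degree $k+2$ and norm at most $8k^2\norm U$.

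\begin{lemma}\label{lem:calc}
Let $U$ be a Hermitian form of degree $k$ with $\norm U\le b$, and let $\theta,\eta>0$. There is a form $0\preceq U'\preceq I$ of degree $k\lceil b^2/(\theta\eta)^2\rceil$ such that $\norm{U'[\phi]-\theta^2(\theta^2+U[\phi]^2)^{-1}}\le\eta$ for all $\phi$.
\end{lemma}
\begin{proof}
Let $\bar U$ be the average of $U$ over $m=\lceil b^2/(\theta\eta)^2\rceil$ disjoint blocks of copies, and put $U'=\theta^2(\theta^2+\bar U^2)^{-1}$. Let $E$ be the isometry $x\mapsto\phi^{km}\otimes x$. Cross terms between blocks vanish, so $\norm{\bar UE-EU[\phi]}\le b/\sqrt m$. Now use $\theta^2/(\theta^2+x^2)=\theta\,\Im(x-i\theta)^{-1}$ and the resolvent identity.
\end{proof}

We will use the following consequence of the Golden--Thompson inequality. For a state $\tau$ and Hermitian $F$ with $\norm F\le1$,
\begin{equation}\label{eq:gt}
\log\tr e^{\log\tau+F}\le\log\tr(\tau e^F)\le\tr(\tau F)+\tr(\tau F^2).
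\end{equation}

\subsection{Learning with short descriptions}

\begin{definition}
An object has an \emph{$\ell$-description}, relative to some fixed data, if it is the output of a program of at most $\ell$ bits that runs for at most $2^\ell$ steps on that data.
\end{definition}

\begin{remark}[Precision]
Matrices are rounded as soon as they are computed. Spectral subspaces are taken of the rounded matrices, and are then replaced by nearby rational subspaces. Below, every inverse and logarithm is applied to a matrix with eigenvalues at least $2^{-\poly(R)}$, where $R$ is the main size parameter, and our inequalities have slack. So $\poly(R)$ bits per entry suffice, and we suppress rounding from now on.
\end{remark}

\begin{lemma}\label{lem:model}
Let $\Psi$ be a state on $\C^N$ and $0<\delta<1$. Suppose that a rule with an $\ell$-description assigns to each state $\sigma\succeq(\delta/N)I$ a list of at most $2^\ell$ Hermitian \emph{tests}. Then there is a state $\sigma\succeq(\delta/N)I$ with a $\poly(\ell,\log N,1/\delta)$-description such that $|\tr(\Psi-\sigma)T|\le4\delta\norm T$ for every test $T$ assigned to $\sigma$.
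\end{lemma}
\begin{proof}
Start with $\tau=I/N$, and let $\sigma=(1-\delta)\tau+\delta I/N$. If a test fails, normalize it and choose its sign so that $\tr(\Psi-\tau)T\ge2\delta$. Replace $\tau$ by the state proportional to $\exp(\log\tau+\delta T)$. By~\eqref{eq:gt}, $\mathrm D(\Psi\|\tau)$ drops by at least $\delta^2$. So there are at most $\delta^{-2}\log N$ steps. The description lists the tests and signs used.
\end{proof}

\begin{lemma}\label{lem:signs}
Let $U$ be Hermitian on $\C^N\otimes Y$ with $\tr_YU^2\preceq DI$. There is an explicit random Hermitian matrix $F$ on $\C^N$, determined by $O(\log(2N)\log(2\dim Y))$ random bits, such that $\E\norm F^2\le6D(1+\log N)$ and, for all matrices $\Delta$,
\[
\E|\tr(\Delta F)|^2=\norm{\tr_{\C^N}((\Delta\otimes I)U)}_2^2 .
\]
\end{lemma}
\begin{proof}
Write $U=\sum_aU_a\otimes E_a$, where $(E_a)$ is an orthonormal basis of Hermitian matrices. Then $\sum_aU_a^2=\tr_YU^2$. Let $F=\sum_a\pm U_a$ with $2r$-wise independent signs, where $r=\max(1,\lceil\log N\rceil)$. The identity follows from pairwise independence. The noncommutative Khintchine inequality~\cite{Tro16} states that $\E\tr F^{2r}\le(2r)^r\tr(\sum_aU_a^2)^r$ for independent signs. The left side is the same for $2r$-wise independent signs, and the norm bound follows.
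\end{proof}

\begin{lemma}\label{lem:heavy}
Let $0\preceq U\preceq I$ on $\cK\otimes Y$ have an $\ell$-description and satisfy $\tr_YU\preceq DI$. Let $\Psi$ be a state on $\cK$. Suppose that $\mu\succeq0$ satisfies $\tr\mu\le1$, $\norm\mu\le\Lambda/D$ and $\tr(\mu U[\Psi])\ge c>0$, where $\Lambda\ge1$. Then there is a projector $\Pi$ on $Y$, with a $\poly(\ell,\log\dim(\cK\otimes Y),\Lambda/c)$-description, such that
\[
\tr(\mu\Pi)\ge c/4,\qquad\rank\Pi\le2D/c,\qquad\tr(\Pi U[\Psi])\ge(c/4)\rank\Pi .
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:model} with the matrices $F$ of Lemma~\ref{lem:signs} as tests. This gives $\sigma$ with $\norm{U[\Psi]-U[\sigma]}_2\le\eta\sqrt D$, where $\eta=c^{3/2}/(8\sqrt\Lambda)$. Since $\norm\mu_2\le\sqrt{\Lambda/D}$, we have $\tr(\mu U[\sigma])\ge3c/4$.

Let $\Pi$ project onto the eigenvalues of $U[\sigma]$ that are at least $c/2$. The first bound follows, and the second follows from $\tr U[\sigma]\le D$. The first bound also gives $\rank\Pi\ge cD/(4\Lambda)$. Hence $\tr(\Pi U[\Psi])\ge(c/2)\rank\Pi-\eta\sqrt{D\rank\Pi}\ge(c/4)\rank\Pi$.
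\end{proof}

\subsection{Recovery maps}

For a state $\sigma_{ABC}$ with $\sigma_B$ invertible and $u\in\mathbb R$, let
\[
\cR_u(Y)=\sigma_{BC}^{1/2+iu}\big(\sigma_B^{-1/2-iu}\,Y\,\sigma_B^{-1/2+iu}\otimes I_C\big)\sigma_{BC}^{1/2-iu}.
\]
This is a channel from $B$ to $BC$. It has at most $\dim C$ Kraus operators, and $\cR_u(\sigma_B)=\sigma_{BC}$.

\begin{theorem}[Junge, Renner, Sutter, Wilde, Winter~\cite{JRSWW18}]\label{thm:rec}
There is $u\in[-1/2,1/2]$ such that the squared fidelity between $\sigma_{ABC}$ and $(\mathrm{id}\otimes\cR_u)(\sigma_{AB})$ is at least $1-2I(A:C|B)_\sigma$.
\end{theorem}

Indeed, Theorem~2.1 of~\cite{JRSWW18} bounds the average over $u$ of minus the logarithm of this fidelity by $I(A:C|B)$. The average is taken under a density that gives $[-1/2,1/2]$ mass $\tanh(\pi/2)>1/2$.

\section{Entropy forces many soft directions}\label{sec:soft}

In this section $d$ is large, $\beta=20\log d$ and $\gamma=10^{-5}/\log^2d$. The integer $R$ satisfies $\log d\le R\le d^{c_0}$, for a sufficiently small constant $c_0>0$.

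\begin{theorem}\label{thm:soft}
Let $H$ be a Hermitian scalar form, and let $0\preceq B\preceq I$ be a form on a subspace $V\subseteq\C^d$, both with $R$-descriptions. Put $A=\beta(I-B)$ and $\cH=H+A$, and suppose that $\cH$ has degree and norm at most $R$. Let $\psi$ maximize $Z(\phi)=\tr e^{-\cH[\phi]}$, and assume $\tr e^{-A[\psi]}\ge1/d$. Put
\[
\rho=e^{-\cH[\psi]}/Z(\psi),\qquad\Theta=\Hess\big(\tr_V\rho\cH\big)[\psi].
\]
Then $\Theta\succeq0$, and at least one of the following holds.
\begin{enumerate}
\item[(a)] There is a subspace $\cT\subseteq\psi^\perp$ of dimension $R$ such that $\norm{(\partial_vA)\rho^{1/2}}_2^2\ge\gamma+\bra v\Theta\ket v$ for every unit $v\in\cT$. Derivatives are taken at $\psi$.
\item[(b)] There is a state $\tau$ on $V$ with a $\poly(R)$-description such that $\tr(\tau B[\psi])=\Omega(1/\log^2d)$.
\end{enumerate}
\end{theorem}

For every $\phi$ we have $\tr(\rho\cH[\phi])-S(\rho)\ge-\log Z(\phi)\ge-\log Z(\psi)$, with equality at $\phi=\psi$. So $\psi$ minimizes $\tr(\rho\cH[\phi])$. By~\eqref{eq:taylor}, $\Theta\succeq0$ and $\tr(\rho\,\partial_v\cH)=0$. The latter gives $\partial_v\cH=\partial_vA-\tr(\rho\,\partial_vA)I$. Define $\Gamma$ on $\psi^\perp$ by
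\[
\bra v\Gamma\ket v=\norm{(\partial_v\cH)\rho^{1/2}}_2^2\le\norm{(\partial_vA)\rho^{1/2}}_2^2 .
\]
If $\Gamma-\Theta$ has $R$ eigenvalues that are at least $\gamma$, then (a) holds. \emph{For the rest of this section we assume that it has fewer}, and we prove (b).

\subsection{States near $\psi$ have little entropy}

Let $\sA$ be a register with space $\Sym^K$, and $\sX$ a register with space $V$. Let $\cN$ count the copies in $\sA$ that are orthogonal to $\psi$.

\begin{lemma}\label{lem:local}
Let $s^{-1}$ and the even integer $K$ exceed a sufficiently large fixed power of $R$. If $\omega$ is a state on $\sA\sX$ supported on $\cN\le sK$, then
\[
\tr(\omega\cH)-S(\sX|\sA)_\omega\ge-\log Z(\psi)-2\gamma s-\poly(R)\,(s^{3/2}+K^{-1/4}).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: removing correlations.} Write $\omega_1$ and $\omega_{12}$ for the marginals on one and two copies. Let
\[
\chi=\max\big\{\,|\tr(\omega_{12}-\omega_1\otimes\omega_1)(O\otimes O)|\ :\ O=O^\dagger,\ \norm O_2\le1\big\}.
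\]
Measure a maximizing $O$ on one copy, discard that copy, and repeat with the conditional state. The conditional marginals $\omega_1$ form a martingale. The outcome lies in $[-1,1]$ and has covariance $\pm\chi$ with the new value of $\tr(\omega_1O)$. So each increment has expected squared Frobenius norm at least $\chi^2$. As $\norm{\omega_1}_2\le1$, there is a fixed number of steps, less than $K/2$, after which $\E\chi^2\le2/K$. Stop there, and discard copies until $K'=K/2$ remain.

The resulting states are still symmetric and supported on $\cN\le sK$. On average, $\tr(\omega\cH)$ is unchanged and $S(\sX|\sA)$ does not decrease. So it suffices to prove the bound for each resulting state, again called $\omega$, with error term
\[
\mathcal E=\poly(R)\big(s^{3/2}+\sqrt{\chi+1/K}\big).
\]

\emph{Step 2: expanding scalar forms.} Let $\phi$ be a top eigenvector of $\omega_1$ and $Q=I-\ket\phi\bra\phi$. Since $\bra\psi\omega_1\ket\psi\ge1-2s$, we can choose the phase so that $\norm{\phi-\psi}=O(\sqrt s)$. Then $Q\preceq2(I-\ket\psi\bra\psi)+O(s)I$. Call a copy \emph{excited} if it lies in $\phi^\perp$. In any symmetric state supported on $\cN\le sK$, any $j\le3$ given copies are all excited with probability $O(s^j)$.

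Define $\Sigma\succeq0$ on $\phi^\perp$ by $\bra v\Sigma\ket{v'}=\bra{\phi v}\omega_{12}\ket{\phi v'}$. Then $\tr\Sigma\le2s$. For unit $v\perp\phi$ put $a(v)=\ket\phi\bra v$. The observables $O=(a+a^\dagger)/\sqrt2$ and $O'=i(a-a^\dagger)/\sqrt2$ have mean zero in $\omega_1$. By symmetry, $O\otimes O+O'\otimes O'$ has mean $2\bra v\Sigma\ket v$ in $\omega_{12}$. Hence $\norm\Sigma\le\chi$.

Next let $\xi=(Q\otimes Q)\omega_{12}\ket{\phi\phi}$, with Schmidt decomposition $\sum_i\xi_i\,e_i\otimes e_i'$. Let $a_1$ denote $a$ on the first copy, and $\bar a$ the average of $a$ over the other copies. Then $\norm\xi^2=\sum_i\xi_i\tr(\omega\,\bar a(e_i')a_1(e_i))$. Also
\[
\tr(\omega\,\bar a\bar a^\dagger)\le\chi+\frac1{K'-1},\qquad\sum_i\tr\big(\omega\,a_1(e_i)^\dagger a_1(e_i)\big)\le1 .
\]
By Cauchy--Schwarz, $\norm\xi^2\le\chi+1/(K'-1)$.

We claim that every Hermitian scalar form $p$ of degree $k\le2R$ and norm $\poly(R)$ satisfies
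\begin{equation}\label{eq:qtaylor}
\tr(\omega p)=p[\phi]+\tr(\Sigma\,\Hess p[\phi])\pm\mathcal E .
\end{equation}
Let $P_i$ project onto exactly $i$ excited copies among the $k$. Expand $p=\sum_{i,j}P_ipP_j$.
\begin{itemize}
\item By Cauchy--Schwarz, the terms with $i+j\ge3$ contribute $\poly(R)s^{3/2}$.
\item The $(0,0)$ term is $p[\phi](1-k\tr\Sigma)$ and the $(1,1)$ term is $\tr(\Sigma\,\iota^\dagger p\iota)$, both up to $\poly(R)s^2$.
\item The $(0,1)$ and $(1,0)$ terms are controlled by the vector obtained from $Q\omega_1\ket\phi=0$ by also projecting the other $k-1$ copies onto $\phi$. This projection changes the vector by $O(ks^{3/2})$, by Cauchy--Schwarz and the bounds on two excited copies and on one.
\item In the same way, the $(0,2)$ and $(2,0)$ terms are at most $\poly(R)(\norm\xi+s^2)$.
\end{itemize}
This proves~\eqref{eq:qtaylor}.

\emph{Step 3: the free energy.} Put $\rho_\phi=e^{-\cH[\phi]}/Z(\phi)$, $\pi=\omega_\sA\otimes\rho_\phi$ and $Y=\cH-I\otimes\cH[\phi]$, with $\cH$ padded to degree $K'$. Then
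\[
\tr(\omega\cH)-S(\sX|\sA)_\omega=-\log Z(\phi)+\mathrm D(\omega\|\pi)+\tr(\omega Y).
\]
In any state on the support of $\pi$, a given set of $R$ copies contains an excited one with probability $O(Rs)$. So the compression of $Y$ to this support has norm $O(R\sqrt{Rs})\le1$. The Gibbs variational principle and~\eqref{eq:gt}, applied on this support, give
\[
\mathrm D(\omega\|\pi)+\tr(\omega Y)\ge\tr(\pi Y)-\tr(\pi Y^2).
\]

Consider the scalar forms
\[
p_1[\phi']=\tr\rho_\phi(\cH[\phi']-\cH[\phi]),\qquad p_2[\phi']=\tr\rho_\phi(\cH[\phi']-\cH[\phi])^2 .
\]
We have $\tr(\pi Y)=\tr(\omega p_1)$. Two random sets of at most $R$ copies intersect with probability $O(R^2/K)$, so $\tr(\pi Y^2)=\tr(\omega p_2)\pm\mathcal E$. Both forms vanish at $\phi$.

Let $\Gamma_\phi$ and $\Theta_\phi$ be defined like $\Gamma$ and $\Theta$, but at $(\phi,\rho_\phi)$. Then $\Hess p_1[\phi]=\Theta_\phi$ and $\Hess p_2[\phi]=\Gamma_\phi+\Gamma'$, where $\bra v\Gamma'\ket v=\norm{(\partial_v\cH)^\dagger\rho_\phi^{1/2}}_2^2$. The second summand has small trace:
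\[
\tr\Gamma'=\tr\big(\rho_\phi\,\nabla\cH\,(\nabla\cH)^\dagger\big)\le R^3 .
\]
So $\tr(\Sigma\Gamma')\le\chi R^3$.

Since $\norm{\phi-\psi}=O(\sqrt s)$, we have $\norm{\rho_\phi-\rho}_1\le\poly(R)\sqrt s$. Hence $\Gamma_\phi-\Theta_\phi$ is within $\poly(R)\sqrt s$ of $\Gamma-\Theta$, both being extended by zero to $\C^d$. By our assumption on the eigenvalues,
\[
\tr\Sigma(\Gamma-\Theta)\le\gamma\tr\Sigma+R\norm\Sigma\norm{\Gamma-\Theta}\le2\gamma s+\mathcal E .
\]
The lemma now follows from~\eqref{eq:qtaylor} and $Z(\phi)\le Z(\psi)$.
\end{proof}

\subsection{A model of many copies}

Let $m=\lceil\log R\rceil$. Choose $1/t$, $K$, $n$ and $1/\delta$, in this order, each of size $\poly(R)$ and each larger than a sufficiently large fixed power of $R$ and of its predecessors. We take $1/t$ to be an integer, $K$ to be even and $n$ to be a multiple of $m$. Put $s=400\,t\log^2d$. Then $2\gamma s\le t/100$, and the last error term in Lemma~\ref{lem:local} is at most $t/100$.

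Consider the state $\Psi=\psi^{K+1}\otimes\rho^{\otimes2n/t}$ on $\Sym^{K+1}\otimes V^{\otimes2n/t}$. Call the first copy $\sA_0$, the other $K$ copies $\sA$, and the remaining registers $\sX_1,\sX_2,\dots$. For a state $\sigma$ on this space, $\sigma_L$ denotes its marginal on $\sA\sX_1\cdots\sX_L$. If $\sigma$ is as in Lemma~\ref{lem:model}, then $\norm{\log\sigma_L}\le(K+2n/t)\log d+\log(1/\delta)$.

Let $L$ be a multiple of $n$ in $[n/t,2n/t)$ and $N=L+n$. Let $\cR_u$ be the recovery map of $\sigma$ that adds $\sX_{L+1},\dots,\sX_N$ to $\sA\sX_1\cdots\sX_L$. Let $\widehat\cH$ be the average over $i\le N$ of $\cH$ acting on $\sA\sX_i$. Let $\Pi^-$ be the antisymmetric projector on $\sA_0$ and the first copy in $\sA$. We assign to $\sigma$ the tests
\[
Y\ \text{ and }\ \cR_u^\dagger(Y)\quad\text{for }Y\in\{\log\sigma_N,\ \widehat\cH,\ \widehat\cH^2\},\qquad\text{and}\qquad(\mathrm{id}\otimes\cR_u)^\dagger(\Pi^-),
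\]
for all such $L$, and all $u$ in a grid of $[-1/2,1/2]$ with spacing $\delta^2$. Fix the state $\sigma$ given by Lemma~\ref{lem:model}. It has a $\poly(R)$-description. Put
\[
c(L)=-\tr(\Psi_L\log\sigma_L).
\]
The next two lemmas complete the proof of Theorem~\ref{thm:soft}.

\begin{lemma}\label{lem:cheap}
There is an $L$ with $c(L+m)-c(L)\le m(S(\rho)+1)$.
\end{lemma}
\begin{proof}
Suppose not. We build a state that contradicts Lemma~\ref{lem:local}.

By the chain rule, the $1/t$ quantities $I(\sA_0:\sX_{L+1}\cdots\sX_{L+n}|\sA\sX_1\cdots\sX_L)_\sigma$ sum to at most $2\log d$. Fix an $L$ for which this quantity is at most $2t\log d$. Let $u$ be the grid point closest to the one in Theorem~\ref{thm:rec}, and put $\omega=\cR_u(\Psi_L)$. Since $\cR_u(\sigma_L)=\sigma_N$, the tests give
\begin{equation}\label{eq:transfer}
|\tr(\omega-\Psi_N)Y|\le8\delta\norm Y\qquad\text{for }Y\in\{\log\sigma_N,\ \widehat\cH,\ \widehat\cH^2\}.
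\end{equation}

\emph{The state $\omega$ is near $\psi$.} We have $\tr(\sigma\Pi^-)=0$. So Theorem~\ref{thm:rec} and the last test give $\tr\big((\psi\otimes\omega)\Pi^-\big)\le5t\log d$. Equivalently, $\tr(\omega\cN)\le10Kt\log d$.

Choose an integer $N_0\in[sK/2,sK]$ with $\Pr_\omega[N_0<\cN\le N_0+R]\le4R/(sK)$, which is possible by averaging. Let $P$ project onto $\cN\le N_0$. By Markov's inequality, $\eta=1-\tr(\omega P)\le1/(20\log d)$. Let $\omega'$ and $\omega''$ be $\omega$ conditioned on $P$ and on $I-P$, respectively.

\emph{Its entropy is high.} Data processing gives $\mathrm D(\omega\|\sigma_N)\le\mathrm D(\Psi_L\|\sigma_L)$. With~\eqref{eq:transfer} and our supposition, this yields
\[
S(\omega)\ge LS(\rho)+c(N)-c(L)-1\ge NS(\rho)+n-1 .
\]

We must check that $\omega''$ does not carry the excess. Purify $\rho^{\otimes L}$, and dilate $\cR_u$ with an environment of dimension at most $d^n$. Then $S(\omega'')\le S(\zeta)+n\log d$, where $\zeta$ is the conditional state of the purifying system. Up to transposition, $\eta\zeta\preceq\rho^{\otimes L}$. The variance of $\log\rho$ in $\rho$ is at most $R^2$, so
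\[
\eta S(\zeta)\le-\eta\tr(\zeta\log\rho^{\otimes L})\le\eta LS(\rho)+R\sqrt L .
\]
Since $S(\omega)\le\log2+(1-\eta)S(\omega')+\eta S(\omega'')$, we obtain $S(\omega')\ge NS(\rho)+0.9n$.

Let $\bar\omega$ be the average over $i\le N$ of the marginal of $\omega'$ on $\sA\sX_i$. Strong subadditivity and concavity give $S(\omega')\le K\log d+N\,S(\sX|\sA)_{\bar\omega}$. As $K\log d\le0.1n$ and $N\le2n/t$,
\begin{equation}\label{eq:gain}
S(\sX|\sA)_{\bar\omega}\ge S(\rho)+0.4t .
\end{equation}

\emph{Its energy is low.} In the product state $\Psi_N$, the operator $\widehat\cH$ has mean $E_0=\tr(\rho\cH[\psi])$ and variance $O(R^4/K)$. By~\eqref{eq:transfer}, $\tr\omega(\widehat\cH-E_0)^2=O(R^4/K)$. The operator $\widehat\cH$ changes $\cN$ by at most $R$. So Cauchy--Schwarz gives
\[
\big|\tr\omega P(\widehat\cH-E_0)P\big|\le\big|\tr\omega P(\widehat\cH-E_0)\big|+\big|\tr\omega P\widehat\cH(I-P)\big|\le O(R^2/\sqrt K)+R\sqrt{4R/(sK)} .
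\]
Hence $\tr(\bar\omega\cH)\le E_0+0.1t$.

With~\eqref{eq:gain} we get $\tr(\bar\omega\cH)-S(\sX|\sA)_{\bar\omega}\le-\log Z(\psi)-0.3t$. But $\bar\omega$ is supported on $\cN\le sK$, so this contradicts Lemma~\ref{lem:local}.
\end{proof}

\begin{lemma}\label{lem:known}
If $c(L+m)-c(L)\le m(S(\rho)+1)$ for some $L$, then alternative (b) holds.
\end{lemma}
\begin{proof}
Let $P$ project onto the eigenvalues of $A[\psi]$ that are at most $\beta/2$. Then $B[\psi]\succeq P/2$. Since $\tr e^{-A[\psi]}\ge1/d$, we also have $\tr\rho(I-P)\le d^{-8}$.

\emph{Step 1: a state on $m$ registers.} Consider the integer-valued observables
\[
Y_1=\lceil\log\sigma_{L+m}\rceil+m+1,\qquad Y_2=\lfloor\log\sigma_L\rfloor\otimes I+I\otimes\lfloor\log\rho^{\otimes m}\rfloor .
\]
By hypothesis, their means in $\Psi_{L+m}$ satisfy $\E Y_1\ge\E Y_2+1$. Both have norm $\poly(R)$. So there is an integer $\lambda$ with $\Pr[Y_1\ge\lambda]-\Pr[Y_2\ge\lambda]\ge1/\poly(R)$. Let $\Pi_1$ project onto $Y_1\ge\lambda$ and $\Pi_2$ onto $Y_2<\lambda$. By the triangle inequality, $\norm{\Pi_1\Pi_2\Psi_{L+m}^{1/2}}_2\ge1/\poly(R)$.

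Write $\Pi_2=\sum_j\Pi^{(j)}\otimes P_j$, where $P_j$ projects onto $\lfloor\log\rho^{\otimes m}\rfloor=-j$ and $\Pi^{(j)}$ onto $\lfloor\log\sigma_L\rfloor<\lambda+j$. There are $\poly(R)$ terms, and each $P_j$ commutes with $\Psi_{L+m}$. So for some $j$, the operators
\[
U=(\Pi^{(j)}\otimes I)\,\Pi_1\,(\Pi^{(j)}\otimes I),\qquad\mu=\rho^{\otimes m}P_jP^{\otimes m}
\]
satisfy $\tr(\mu U[\Psi_L])\ge c$ with $c=1/\poly(R)$. Here inserting $P^{\otimes m}$ cost at most $md^{-8}$.

Since $\Pi_1\preceq e^{m+2-\lambda}\sigma_{L+m}$, the partial trace of $U$ over the last $m$ registers is at most $D=e^{m+2+j}$. Also $\mu\preceq(\Lambda/D)P^{\otimes m}$ with $\Lambda=e^{m+3}=O(R)$. The operator $U$ is specified by $\sigma,L,\lambda$ and $j$. So Lemma~\ref{lem:heavy} gives a projector $\Pi$ with a $\poly(R)$-description and
\[
\tr(\Pi P^{\otimes m})\ge\frac{cD}{4\Lambda}\ge\frac{c^2}{8\Lambda}\rank\Pi .
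\]
Thus $\nu=\Pi/\rank\Pi$ satisfies $\tr(\nu P^{\otimes m})\ge R^{-b}$ for a constant $b$.

\emph{Step 2: a state on one register.} Measure $P$ on the $m$ registers of $\nu$ in turn. As $m\ge\log R$, there is an $i$ such that the $i$th measurement succeeds with probability at least $e^{-b}$, given that the earlier ones did. Let $\nu'$ be the state of register $i$ under this conditioning, and $\nu_i$ its unconditioned state. Then $\nu'\preceq R^b\nu_i$ and $\tr(\nu'B[\psi])\ge e^{-b}/2$.

For $0\le a<5\log d$, let $Q_a$ project onto the eigenvalues of $\nu_i$ in $(2^{-a-1},2^{-a}]$. Let $Q_\infty$ project onto the rest, so that $\tr(\nu'Q_\infty)\le R^bd^{-2}\le1/d$. The pinching inequality gives $\nu'\preceq O(\log d)\sum_aQ_a\nu'Q_a$. So for some finite $a$, the operator $\mu'=Q_a\nu'Q_a$ satisfies $\tr(\mu'B[\psi])=\Omega(1/\log^2d)$. Moreover $\norm{\mu'}\le2R^b/\rank Q_a$.

Apply Lemma~\ref{lem:heavy} to $Q_aBQ_a$ and $\mu'$, with $D=\rank Q_a$ and with copies of $\psi$ as the state. The resulting projector, normalized, is the state $\tau$ required in (b).
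\end{proof}

\section{Maximizing bounded forms}\label{sec:alg}

We now prove Theorem~\ref{thm:main}. If $\alpha$ is bounded below by a constant, searching a net of the sphere suffices. So assume that $\alpha$ is sufficiently small, which also makes $d$ large. Put $C=1000$ and
\[
J=\Big\lfloor\frac{\log(1/\alpha)}{2\log C}\Big\rfloor,\quad q=\lceil d^{20\alpha}\rceil,\quad k_j=q^{C^{j+1}}\ \ (0\le j\le J),\quad g=k_J^{-C},\quad R=\lceil d^{4/J}\rceil .
\]
Since $k_J=d^{O(\sqrt\alpha)}$, we have $k_J^{C+1}\le d^{1/J}$. Since $\log q\ge20(\log d)^{2/3}$, every fixed power of $\log d$ is $q^{o(1)}$. The parameter $R$ is in the range required in Section~\ref{sec:soft}, and $\beta,\gamma$ are as defined there. Let $\ell$ be a sufficiently large fixed power of $R$.

\subsection{The algorithm}

A \emph{configuration} consists of states $\tau_j\succeq d^{-2k_j}I$ on $\Sym^{k_j}$, for $0\le j\le J$. With $w_j=k_j^{-3}$, it defines
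\[
H_{\le j}=-f-\sum_{i\le j}w_i\log\tau_i,\qquad H=H_{\le J},\qquad\Phi=\min_\phi H[\phi].
\]
We have $0\preceq-w_i\log\tau_i\preceq2k_i^{-2}\log d$. So $\norm{H_{\le j}}\le2$, and every minimizer of $H$ maximizes $f$ up to $\eps/2$. Call $\psi$ \emph{near-optimal} if $H[\psi]\le\Phi+g$.

An \emph{update} consists of a level $j$, a number $s\in[-1,1]$ and a Hermitian scalar form $F$ of degree $k_j$ with $\norm F\le1$. It must have an $\ell$-description relative to $f$ and the current configuration. It replaces $\tau_j$ by
\[
\tau_j'=(1-d^{-k_j})\frac{e^{\log\tau_j+sF}}{\tr e^{\log\tau_j+sF}}+d^{-k_j}\frac I{\dim\Sym^{k_j}} .
\]
By~\eqref{eq:gt} and operator monotonicity of the logarithm, the new objective $H'$ satisfies
\begin{equation}\label{eq:update}
H'[\phi]\le H[\phi]-w_js\big(F[\phi]-\tr\tau_jF\big)+w_js^2+g\qquad\text{for all }\phi .
\end{equation}

The algorithm starts from maximally mixed states and tries every sequence of at most $1/g$ updates. For each sequence it computes the one-copy marginal of $\tau_0$, and the span $V_0$ of its eigenvectors with eigenvalue above $1/q$. It evaluates $f$ on an $\eps/(8k)$-net of the unit sphere of $V_0$. Finally it outputs the best vector seen. As $\dim V_0<q$, the running time is $\exp(\poly(R))=\exp(d^{O(1/\log(1/\alpha))})$.

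Call a configuration \emph{stable} if no update lowers $\Phi$ by $g$ or more. The value $\Phi$ always lies in an interval of length $\eps/2$, so the algorithm visits a stable configuration. \emph{Fix one.} From now on, descriptions are relative to it and to $f$. It remains to show that every minimizer of $H$ is close to $V_0$.

\subsection{Two consequences of stability}

\begin{lemma}\label{lem:first}
If $\psi$ is near-optimal and $F$ is admissible in an update at level $j$, then
\[
|F[\psi]-\tr\tau_jF|\le k_J^{-400}.
\]
\end{lemma}
\begin{proof}
Use~\eqref{eq:update} at $\psi$, with $s=\pm\sqrt{g/w_j}$. Stability bounds the difference by $4\sqrt{g/w_j}$.
\end{proof}

\begin{lemma}\label{lem:second}
Let $\psi$ be near-optimal and $j<J$. Let $A$ be a Hermitian form on $V$ with an $R$-description, degree at most $k_j$ and norm at most $\beta$. Let $\cT_0\subseteq\psi^\perp$ be spanned by the eigenvectors of $\Hess H_{\le j}[\psi]$ with eigenvalue at most $k_j^{-8}$. Then, summing over an orthonormal basis of $\cT_0$,
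\[
\sum_v\norm{\partial_vA}_2^2<\dim V/k_j .
\]
\end{lemma}
\begin{proof}
Suppose not. Pad $A$ to degree $k_j$ and apply Lemma~\ref{lem:signs} with $D=\beta^2\dim V$. The random form $F$ satisfies
\[
\E\sum_v|\partial_vF|^2\ge\dim V/k_j,\qquad\E\norm F^2\le k_j^2\dim V .
\]
So some outcome, after normalization, has $\norm F=1$ and $|\partial_vF|\ge a:=k_j^{-3/2}$ for a unit vector $v\in\cT_0$. This $F$ is admissible.

Put $r=k_j^{-9}$, and expand $H_{\le j}$ along $v$ by~\eqref{eq:taylor}. The numbers $z$ with $|z|=r$ and $\Re(z^2u)\le0$ include a quarter circle. At one of its endpoints, $|\Re(z\,\partial_vF)|\ge ra/\sqrt2$. Replacing $z$ by $-z$ if necessary, we also have $\Re(z\,\partial_vH_{\le j})\le0$. The levels above $j$ vary by at most $1/k_{j+1}$ in total. Therefore
\[
H[\psi_z]\le\Phi+g+r^2k_j^{-8}+O(r^3k_j^{3/2})+1/k_{j+1}\le\Phi+O(k_j^{-25}).
\]
By~\eqref{eq:taylor} for $F$ and Lemma~\ref{lem:first}, $|F[\psi_z]-\tr\tau_jF|\ge ra$. Update with $|s|=ra/2$ and the matching sign. By~\eqref{eq:update}, this lowers the objective at $\psi_z$ by at least $w_jr^2a^2/4-g=k_j^{-24}/4-g$. So $\Phi$ drops by more than $g$, which contradicts stability.
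\end{proof}

\subsection{Growing a subspace}

Put $w=g/(2\log d)$ and $\kappa_j=k_j^{1/10}$.

\begin{definition}
A \emph{$j$-feature} is a triple $(V,W,\theta)$. Here $V\subseteq\C^d$ is a subspace, $q^{-1/4}\le\theta\le1$, and $W$ is a Hermitian form on $V$ of degree and norm at most $\kappa_j$. We require
\[
W[\phi]\succeq0\ \text{ for all }\phi,\qquad W[\tau_j]\preceq I/q,
\]
where $W$ is padded to degree $k_j$ in the second condition. Let $r(\phi)$ count the eigenvalues of $W[\phi]$ that are at least $\theta$. The \emph{score} of the feature is
\[
\max_\phi\big(\log r(\phi)-(H[\phi]-\Phi)/w\big).
\]
\end{definition}

A score is at most $\log d$. If it is at least $-\log d$, then any vector attaining it is near-optimal. Every feature we use is produced from $f$ and the configuration by at most $\log d$ of the explicit steps below. These act on spaces of dimension $d^{O(k_J)}$, so all forms that occur have $R$-descriptions.

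\begin{lemma}\label{lem:step}
Let $(V,W,\theta)$ be such a $j$-feature, with $j<J$, $\theta\ge\beta q^{-1/4}$ and score $x\ge-\frac12\log d$. Then one of the following exists.
\begin{enumerate}
\item \emph{(Shrink)} A $j$-feature $(V_1,W_1,\theta/\beta)$ with $\dim V_1<\dim V/q$ and score at least $x-\log2$.
\item \emph{(Grow)} A $(j+1)$-feature $(V',W',\gamma/4)$ with $V'\subseteq V$ and score at least $x+\frac3J\log d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:calc} to $W$ with parameters $\theta/\beta$ and $1/q$. Call the result $I-B$, and put $A=\beta(I-B)$. These forms have degree at most $\kappa_j^3q^3\le k_j$, and we pad them to degree $k_j$. For every $\phi$,
\begin{equation}\label{eq:AB}
B[\phi]\preceq(\beta/\theta)W[\phi]+I/q,
\end{equation}
and $\bra yA[\phi]\ket y\le\norm y^2$ whenever $y$ lies in the spectral subspace where $W[\phi]\ge\theta$.

Next apply Lemma~\ref{lem:calc} to the form $\Hess H_{\le j}$, with parameters $k_j^{-10}$ and $k_j^{-4}$. Multiply the result on both sides by $I-\ket\phi\bra\phi$, and call this $T$. Then $0\preceq T[\phi]\preceq I$, and $T[\phi]$ is an approximate projector onto the directions in which $H_{\le j}$ is flat. Define
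\[
W^+[\phi]=\nabla A\,(T[\phi]\otimes I)\,(\nabla A)^\dagger=k_j^2\,\bra{\phi^{k_j}}A\,\big(\phi^{k_j-1}\otimes T[\phi]\otimes I\big)\,A\ket{\phi^{k_j}} .
\]
The last expression shows that $W^+$ is a form on $V$ of degree and norm at most $k_j^{40}\le\kappa_{j+1}$. Its values are positive semidefinite. Let $V_1$ be spanned by the eigenvectors of $W^+[\tau_{j+1}]$ with eigenvalue above $1/q$, and let $P_1$ project onto $V_1$. Let $\psi$ attain the score $x$.

\begin{claim}
$\dim V_1<\dim V/q$.
\end{claim}
\noindent Apply Lemma~\ref{lem:first} at level $j+1$ to $\tr_V(P_1W^+)/(\kappa_{j+1}\dim V_1)$. This gives $\tr(P_1W^+[\psi])\ge\dim V_1/(2q)$. With $\cT_0$ as in Lemma~\ref{lem:second}, we have $T[\psi]\preceq P_{\cT_0}+2k_j^{-4}I$. Also $\norm{\nabla A}^2\le k_j\beta^2$. Summing over a basis of $\cT_0$, we get $\sum_v\norm{\partial_vA}_2^2\ge\dim V_1/(4q)$. Since $k_j\ge4q^2$, Lemma~\ref{lem:second} proves the claim.

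\medskip
Let $E$ be the spectral subspace where $W[\psi]\ge\theta$, of dimension $r=r(\psi)$. Consider the compression of $P_1$ to $E$. Suppose first that at least $r/2$ of its eigenvalues are at least $1/\beta$. Then $P_1W[\psi]P_1\succeq\theta P_1P_EP_1$ has at least $r/2$ eigenvalues that are at least $\theta/\beta$. So $W_1=P_1WP_1$ gives the first alternative.

Otherwise there is a subspace of $E$, of dimension at least $r/2$, on which $\norm{P_1y}^2\le\norm y^2/\beta$. Let $V'$ be the orthogonal complement of $V_1$ in $V$, with projector $P'$. Let $A'$, $B'$ and $W'$ be the compressions of $A$, $B$ and $W^+$ to $V'$. By the choice of $V_1$, the triple $(V',W',\gamma/4)$ is a $(j+1)$-feature. It remains to bound its score.

For $y$ in the subspace just found, $\norm{A[\psi]^{1/2}P'y}\le2\norm y$ and $\norm{P'y}^2\ge\norm y^2/2$. So $A'[\psi]$ has at least $r/2$ eigenvalues that are at most $8$. Let $\psi'$ maximize $\tr e^{-\cH[\phi]}$ for $\cH=H/w+A'$, and put $Z'=\tr e^{-A'[\psi']}$. Comparing with $\psi$,
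\begin{equation}\label{eq:Z}
\log Z'-(H[\psi']-\Phi)/w\ge x-9 .
\end{equation}
So $Z'\ge1/d$, and $\psi'$ is near-optimal. The degree and norm of $\cH$ are at most $k_J^{C+1}\le R$. Thus Theorem~\ref{thm:soft} applies at $\psi'$, with $\rho=e^{-A'[\psi']}/Z'\preceq I/Z'$.

\emph{Alternative (b) is impossible.} Let $\tau$ be a state on $V'$ with a $\poly(R)$-description. By the choice of $\ell$, the form $\tr_V(\tau W)/\kappa_j$ is admissible at level $j$. Lemma~\ref{lem:first} and $W[\tau_j]\preceq I/q$ give $\tr(\tau W[\psi'])\le2/q$. By~\eqref{eq:AB}, $\tr(\tau B'[\psi'])\le q^{-1/2}=o(1/\log^2d)$.

\emph{So alternative (a) holds.} Let $\cT$ be the subspace it provides, and let $v\in\cT$ be a unit vector. We first check that $T[\psi']$ nearly fixes $v$. The operator $w\Theta$ differs from $\Hess H_{\le j}[\psi']$ by the Hessians of the higher levels and of $w\tr_{V'}\rho A'$. These have total norm at most $\frac12k_{j+1}^{-1/2}$. In particular $\norm{w\Theta}\le5k_j$. Since $\Theta\succeq0$ and $\bra v\Theta\ket v\le k_j\beta^2$, we get $\norm{w\Theta v}^2\le5wk_j^2\beta^2$. Hence
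\[
\norm{\Hess H_{\le j}[\psi']\,v}\le k_{j+1}^{-1/2},\qquad\text{and so}\qquad\norm{T[\psi']v-v}\le2k_j^{-4}.
\]

Let $G$ be the restriction of $\nabla A'\,(T[\psi']\otimes I)$ to $\cT\otimes V'$. Then $\norm G^2\le k_j\beta^2$. By (a) and the last display, $\tr\big(G^\dagger G(I\otimes\rho)\big)\ge R\gamma/2$. Let $r'$ count the eigenvalues of $G^\dagger G$ that are at least $\gamma/4$. Since $\tr(I\otimes\rho)=R$ and $\rho\preceq I/Z'$,
\[
R\gamma/2\le R\gamma/4+k_j\beta^2r'/Z',\qquad\text{so}\qquad r'\ge\frac{R\gamma Z'}{4k_j\beta^2}.
\]
Finally $T[\psi']\succeq T[\psi']P_\cT T[\psi']$, so $W'[\psi']\succeq GG^\dagger$. With~\eqref{eq:Z}, the new score is at least $x+\log R-2\log k_j\ge x+\frac3J\log d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\psi$ minimize $H$ in the stable configuration, and let $P$ project onto $V_0^\perp$. Suppose that $\norm{P\psi}\ge\eps/(16k)$. Then
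\[
V=V_0^\perp,\qquad W[\phi]=P\ket\phi\bra\phi P,\qquad\theta=(\eps/16k)^2\ge q^{-1/10}/256
\]
is a $0$-feature with score at least $0$. Apply Lemma~\ref{lem:step} repeatedly.

The space $V$ never gets larger, so there are at most $\log d/\log q\le(\log d)^{1/3}$ shrink steps in total. Together they divide the threshold by at most $\beta^{(\log d)^{1/3}}=q^{o(1)}$, and lower the score by at most $(\log d)^{1/3}$. So the hypotheses of the lemma continue to hold until we have made $J$ grow steps. The score is then at least $3\log d-(\log d)^{1/3}>\log d$, which is impossible.

Hence $\norm{P\psi}<\eps/(16k)$, and the net contains a vector within $\eps/(4k)$ of $\psi$. Its value under $f$ is within $\eps/2$ of that of $\psi$, and so within $\eps$ of the maximum.
\end{proof}

\section{Bounding the complexity of $\QSi_3$ and $\QMA(2)$}\label{sec:apps}

We first turn a largest eigenvalue into a scalar form.

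\begin{lemma}\label{lem:or}
Let $0\preceq U\preceq I$ be a form of degree $k$ on a space $V$ of dimension $d\ge2$, and let $0<\eps\le1$. There is an explicit scalar form $0\preceq f\preceq2I$ of degree $O(k\eps^{-3}\log d)$ such that $\norm{U[\phi]}\le f[\phi]\le\norm{U[\phi]}+\eps$ for all $\phi$.
\end{lemma}
\begin{proof}
Let $r=\lceil8\eps^{-1}\log d\rceil$ and $m=\lceil32r/\eps^2\rceil$. Let $\bar U$ be the average of $U$ over $m$ disjoint blocks of copies, and put $f=(\tr_V\bar U^r)^{1/r}$. Then $f\preceq d^{1/r}I\preceq(1+\eps/4)I$.

The function $y^{1/r}$ is operator monotone and operator concave. So for every unit $x\in V$,
\[
f\succeq\big(\bra x\bar U^r\ket x\big)^{1/r}\succeq\bra x\bar U\ket x .
\]
This gives the lower bound.

For the upper bound, write $\bar U=U[\phi]+\frac1m\sum_i\Delta_i$, where $\norm{\Delta_i}\le1$ and $\Delta_i[\phi]=0$. Expand $\bar U^r[\phi]$ into words. A word vanishes if some index $i$ occurs in it exactly once. Among sequences of $j\le r$ indices, the fraction with at most $j/2$ distinct values is at most $(2r/m)^{j/2}$. Hence $\norm{\bar U^r[\phi]}\le(\norm{U[\phi]}+\eps/4)^r$. By Jensen's inequality, $f[\phi]\le d^{1/r}(\norm{U[\phi]}+\eps/4)\le\norm{U[\phi]}+\eps$.
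\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qs3}]
By the minimax theorem, the last two quantifiers in~\eqref{eq:val} commute, as was observed for the second level in~\cite{GSSSY18}. So
\[
\mathrm{val}(C)=1-\min_{\rho_1,\rho_3}\big\|I-\tr_{13}\big(C(\rho_1\otimes I\otimes\rho_3)\big)\big\| .
\]
Let $\phi\in\C^d\otimes\C^d\otimes\C^{d^2}$, and let $\rho_1$ and $\rho_3$ be its marginals on the first two factors. Every pair of states arises in this way. Reading $\rho_1$ from one copy of $\phi$ and $\rho_3$ from another, the operator inside the norm becomes a form $0\preceq U\preceq I$ of degree $2$.

Apply Lemma~\ref{lem:or} with $\eps=d^{-\alpha}/4$, and then Theorem~\ref{thm:main} to $-f/2$ in dimension $d^4$, with error $\eps$. The ratio of degree to error is $d^{O(\alpha)}$, which gives the stated running time. As in Section~\ref{sec:alg}, a net suffices if $\alpha$ is not small.

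For the second statement, compute $C$ to sufficient precision in time $2^{\poly(n)}$, and take $\alpha=\Theta(p^{-1/3})$.
\end{proof}

\begin{remark}[Many provers]\label{rem:many}
Let $0\preceq M\preceq I$ act on $m$ registers of dimension $d$, and let $h$ be its largest expectation in a product state. Take $k=\lceil m\log(m/\eps)\rceil$ copies of $\phi\in\C^m\otimes\C^d$, and measure the first factor of each. Reject if some label in $\{1,\dots,m\}$ is missing. Otherwise apply $M$ to one copy with each label.

Given the labels, the copies are in a product state, so this test accepts with probability at most $h$. It accepts $m^{-1/2}\sum_i\ket i\ket{\psi_i}$ with probability at least $h-\eps$ when the $\psi_i$ are optimal. So Theorem~\ref{thm:main} approximates $h$ in time $\exp(d^{O(1/\log(1/\alpha))})$ whenever $m,1/\eps\le d^\alpha$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
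For error $d^{-o(1)}$, Theorem~\ref{thm:qs3} gives time $\exp(d^{o(1)})$, and a polynomial-time reduction has $d\le\poly(n)$. Approximating $\hsep$ is $\NP$-hard for error $d^{-b}$, for some constant $b$~\cite{BT09,LNN12}. Padding the registers to dimension $d^{\lceil b/a\rceil}$ gives hardness for error $d^{-a}$.

For the second part, pad the proofs so that $n\le d\le\poly(n)$. A quantum computer can estimate every entry of $C$ to inverse polynomial precision in polynomial time. Now apply Theorem~\ref{thm:qs3}.
\end{proof}

\end{document}
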